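# Reconstruction of schemes from their condensed fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an infinite finitely generated field. We prove that every geometrically connected quasi-projective $k$-scheme is determined, up to universal homeomorphism, by its condensed fundamental group together with the map to the absolute Galois group of $k$. There is no hyperbolicity hypothesis, and no restriction on the dimension, the singularities or the characteristic. Thus the étale topos in the reconstruction theorems of Voevodsky and Carlson–Haine–Wolf can be replaced by a single group. For normal varieties over sub-$p$-adic fields we also recover dominant morphisms. The main tool is a stability theorem, which turns homomorphisms of condensed fundamental groups into homomorphisms between étale fundamental groups of semilocal rings.

## 0 Introduction

Grothendieck's letter to Faltings [Gr] proposes two ways to recover a scheme over a finitely generated field $k$ from topological data. The first uses only the étale fundamental group. It can succeed only for special schemes, since $\mathbf P^n_k$ and $\operatorname{Spec}k$ have the same fundamental group. The second applies to all schemes of finite type. However, it uses the whole étale topos, which contains the Zariski space and the Galois groups of all residue fields. For infinite $k$, the second proposal is a theorem of Voevodsky [Vo] and Carlson–Haine–Wolf [CHW]. In this paper we combine the advantages of the two: there is a fundamental group that determines *every* quasi-projective scheme.

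The points of the étale topos of $X$ form a condensed category $\operatorname{Gal}(X)$. Inverting all of its morphisms gives the *condensed homotopy type* $\Pi^{\mathrm{cond}}_\infty(X)$ of [BGH, 13.8.10] and [H+]. We write $\pi_1^{\mathrm{cond}}(X)$ for its fundamental group. It is shown in [H+] that for normal $X$ the quasiseparated quotient of this group is the étale fundamental group, and also that $\pi_1^{\mathrm{cond}}(\mathbf A^1_{\mathbf C})\neq1$. We show that the non-separated structure responsible for this example is enough to recover $X$.

Universal homeomorphisms do not change the étale topos. So the most that can be recovered is the absolute weak normalization $X^{\mathrm{awn}}$, which is the seminormalization in characteristic $0$ and the perfection in characteristic $p$. Below, base points are $\bar k$-points, and "out" means modulo conjugation by elements that map to $1\in G_k$.

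**0.1 Theorem.** *Let $k$ be an infinite finitely generated field, and let $X$ and $Y$ be geometrically connected quasi-projective $k$-schemes. Then the natural map*
$$\operatorname{Isom}_k(X^{\mathrm{awn}},Y^{\mathrm{awn}})\longrightarrow\operatorname{Isom}^{\mathrm{out}}_{G_k}\big(\pi_1^{\mathrm{cond}}(X),\pi_1^{\mathrm{cond}}(Y)\big)$$
*has a retraction that is compatible with composition. In particular, $X^{\mathrm{awn}}\cong Y^{\mathrm{awn}}$ over $k$ if and only if $\pi_1^{\mathrm{cond}}(X)\cong\pi_1^{\mathrm{cond}}(Y)$ over $G_k$.*

The theorem applies, for example, to affine and projective spaces, K3 surfaces and abelian varieties, and to singular and reducible schemes.

**0.2 Corollary.**

1. *Let $k$ be as in Theorem 0.1, and let $X$ and $Y$ be any quasi-projective $k$-schemes. Then $X^{\mathrm{awn}}\cong Y^{\mathrm{awn}}$ over $k$ if and only if $\Pi^{\mathrm{cond}}_\infty(X)\simeq\Pi^{\mathrm{cond}}_\infty(Y)$ over $\mathrm BG_k$.*
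2. *Let $X$ and $Y$ be geometrically connected quasi-projective schemes over possibly different finitely generated fields of characteristic $0$. If $\pi_1^{\mathrm{cond}}(X)\cong\pi_1^{\mathrm{cond}}(Y)$ as condensed groups, then $X$ and $Y$ have isomorphic seminormalizations.*

We also treat morphisms that are not invertible. A field is *sub-$p$-adic* if it embeds into a finitely generated extension of $\mathbf Q_p$. Call a homomorphism of condensed groups *open* if its image on underlying groups has finite index.

**0.3 Theorem.** *Let $k$ be sub-$p$-adic, and let $X$ and $Y$ be normal geometrically connected quasi-projective $k$-schemes. Then the natural map*
$$\operatorname{Hom}^{\mathrm{dominant}}_k(X,Y)\longrightarrow\operatorname{Hom}^{\mathrm{open,out}}_{G_k}\big(\pi_1^{\mathrm{cond}}(X),\pi_1^{\mathrm{cond}}(Y)\big)$$
*has a retraction $r$ that is compatible with composition. Moreover, $\theta$ and $r(\theta)$ induce the same outer homomorphism of étale fundamental groups.*

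We do not know whether these two retractions are injective.

The difficulty is that a ramified cover of $Y$ does not define a representation of $\pi_1^{\mathrm{cond}}(Y)$. It is therefore unclear how to pull such a cover back along a homomorphism. We show that this can be done for all covers that are unramified at a suitable finite set of points. Write $X_\Sigma$ for the semilocalization of $X$ at a finite set $\Sigma$.

**0.4 Theorem** (see Theorem 2.3). *Let $X$ and $Y$ be connected quasi-projective schemes over arbitrary fields. Every homomorphism $\pi_1^{\mathrm{cond}}(X)\to\pi_1^{\mathrm{cond}}(Y)$ functorially induces a morphism of ind-profinite groups $\{\pi_1(X_\Sigma)\}_\Sigma\to\{\pi_1(Y_T)\}_T$.*

### Earlier work

Besides [Vo] and [CHW], reconstruction from the étale topos is proved by Berens [Be] in positive characteristic, and by Carlson–Stix [CS] over sub-$p$-adic fields and certain higher-dimensional bases. These results give full faithfulness for morphisms that preserve closed points. They use the underlying space of the topos, which we do not have.

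Reconstruction from étale fundamental groups or étale homotopy types is known for hyperbolic curves [Mo], for smooth subvarieties of products of hyperbolic curves [SS], and for elementary anabelian varieties [Ca]. The formulation in terms of a retraction follows Schmidt–Stix [SS]. We know of no earlier reconstruction theorem for the condensed homotopy type.

Three ideas in the proof have earlier sources.

- The majority argument of Lemma 2.1 comes from homomorphism testing [BLR], [BCLR]. Farah and others use such stability results to lift measurable homomorphisms between quotient groups; see [FGVV].
- The use of the Steinberg relation in §4 adapts the detection of valuations in birational anabelian geometry [Wa], [BT].
- Recognizing a function from the values of its Kummer class, as in Lemma 3.6, goes back to [Vo].

### Linear overview

In §1 we define the groups involved, and in §2 we prove Theorem 0.4. Section 3 collects the Kummer theory we need. In §4 we show that an isomorphism of condensed fundamental groups induces a map on almost all closed points. In §5 we show that this map is algebraic, and deduce Theorem 0.1 and Corollary 0.2. Section 6 proves Theorem 0.3 and depends only on §§1–2.

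### Notational conventions

1. $\bar k$ is an algebraic closure of $k$, and $G_k=\operatorname{Aut}(\bar k/k)$.
2. $V^\nu$ is the normalization of $V_{\mathrm{red}}$.
3. $\pi_1$ is the étale fundamental group, and $\operatorname{Pt}(V)$ is the category of points of $V_{\text{ét}}$.
4. A *cover* is a finite étale morphism. Finite surjections of noetherian schemes are morphisms of effective descent for covers [SGA1, IX.4.7]. We use this freely.

## 1 Background on condensed and semilocal fundamental groups

In this section and the next, $X$ and $Y$ are connected quasi-projective schemes over fields, equipped with geometric base points.

### The two groups

**1.1 Recollection** ([BGH], [H+, §3]). Let $S$ be an extremally disconnected profinite set. An *$S$-family of points* of $X$ is a left exact left adjoint $X_{\text{ét}}\to\operatorname{Sh}(S)$ that takes constructible sheaves to locally constant sheaves with finite stalks. These functors and their natural transformations form the category $\operatorname{Gal}(X)(S)$. Its classifying anima is $\Pi_\infty^{\mathrm{cond}}(X)(S)$.

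Hence an element of $\pi_1^{\mathrm{cond}}(X)(S)$ is represented by a finite zigzag of $S$-families that starts and ends at the constant family at the base point. Two zigzags represent the same element if they differ by finitely many compositions and cancellations. We have $\operatorname{Gal}(X)(*)=\operatorname{Pt}(X)$, the category of geometric points and étale specializations. For a field $K$, we have $\pi_1^{\mathrm{cond}}(\operatorname{Spec}K)=G_K$.

**1.2 Observation.** Suppose that $X$ is normal with function field $K$, and that the base point is generic. The strict henselizations of $X$ are domains. So $G_K$ acts transitively on the nonempty set of specializations from the base point to any given geometric point, and the stabilizers are the inertia groups. It follows that $G_K\to\pi_1^{\mathrm{cond}}(X)(*)$ is surjective and kills every inertia group.

**1.3 Definition.** For a finite set $\Sigma\subset|X|$, let $X_\Sigma$ be the limit of the open subschemes containing $\Sigma$. Since $X$ is quasi-projective, $X_\Sigma$ is the spectrum of a semilocal ring. When $\Sigma$ is big enough, $X_\Sigma$ is connected and contains the base point.

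The *semilocal fundamental group* is the ind-profinite group $\pi_1^{\mathrm{sl}}(X)=\{\pi_1(X_\Sigma)\}_\Sigma$. Thus
$$\operatorname{Hom}\big(\pi_1^{\mathrm{sl}}(X),\pi_1^{\mathrm{sl}}(Y)\big)=\lim_\Sigma\operatorname*{colim}_T\operatorname{Hom}_{\mathrm{cts}}\big(\pi_1(X_\Sigma),\pi_1(Y_T)\big).$$
Using only sets of closed points gives the same ind-object. We write $\pi_1^\infty(X)=\operatorname{colim}_\Sigma\pi_1(X_\Sigma)$ for the colimit in abstract groups.

**1.4 Construction.** A zigzag in $\operatorname{Pt}(X)$ involves finitely many points, so it defines a path in some $X_\Sigma$. A relation between two zigzags also involves finitely many points. We obtain a natural homomorphism $\pi_1^{\mathrm{cond}}(X)(*)\to\pi_1^\infty(X)$.

### Escaping sequences

**1.5 Definition.** A *test* on $Y$ is a continuous homomorphism $\rho\colon\pi_1(U)\to Q$, where $Q$ is a finite group and $U\subset Y$ is a connected open containing the base point. The test is *defined at* $T$ if $T\subset U$. The group $\pi_1(Y_T)$ is the limit of the groups $Q$ over all tests defined at $T$.

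A sequence of tests $\rho_i\colon\pi_1(U_i)\to Q_i$ *escapes* if every point of $Y$ lies in $U_i$ for $i\gg0$. In that case, each $\gamma\in\pi_1^\infty(Y)$ gives a sequence $\rho_i(\gamma)$ that is well defined up to finitely many terms.

**1.6 Lemma.** *Let $\mathcal B$ be a collection of tests that contains, for every finite $T\subset|Y|$, a test defined at $T$. Then $\mathcal B$ contains an escaping sequence.*

*Proof.* Choose tests in $\mathcal B$ inductively. Require $U_i$ to contain the generic points of $Y$, and the generic points of every intersection of sets $Y\smallsetminus U_j$ with $j<i$. Then intersecting with a later complement always lowers the dimension. So any $\dim Y+1$ of the complements have empty intersection. ∎

Profinite groups carry their Haar probability measure. Two distinct continuous homomorphisms to a finite group agree only on a proper open subgroup, hence on a set of measure at most $1/2$.

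**1.7 Lemma.** *Let $H$ be a profinite group, and let $\alpha,\beta\colon H\to\pi_1(Y_T)$ be continuous homomorphisms that become equal in $\pi_1^\infty(Y)$. Then they become equal in $\pi_1(Y_{T'})$ for some $T'\supset T$.*

*Proof.* Otherwise Lemma 1.6 gives an escaping sequence of tests defined at $T$ with $\rho_i\alpha\ne\rho_i\beta$ for all $i$. Each $h\in H$ satisfies $\rho_i\alpha(h)=\rho_i\beta(h)$ for $i\gg0$. By dominated convergence, the set on which $\rho_i\alpha$ and $\rho_i\beta$ agree has measure tending to $1$. This is a contradiction. ∎

## 2 The stability theorem

The goal of this section is Theorem 0.4. We first treat homomorphisms out of a profinite group, and then pass to schemes by descent.

### Profinite source

**2.1 Lemma** (cf. [BLR], [BCLR]). *Let $b\colon H\to Q$ be a Borel map from a profinite group to a finite group. Suppose that the pairs $(g,h)$ with $b(gh)\neq b(g)b(h)$ form a set of measure $\varepsilon<1/6$. Then there is a continuous homomorphism $\beta\colon H\to Q$ such that, for every $g$, the equality $b(gh)b(h)^{-1}=\beta(g)$ holds on a set of $h$ of measure at least $1-2\varepsilon$.*

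*Proof.* Put $c_g(h)=b(gh)b(h)^{-1}$. Fix $g$, choose $h$ and $h'$ independently at random, and put $u=h^{-1}h'$. Each of the equalities
$$b(gh')=b(gh)b(u),\qquad b(h')=b(h)b(u)$$
fails with probability $\varepsilon$. So $c_g(h)=c_g(h')$ with probability at least $1-2\varepsilon$. Hence $c_g$ takes one value, $\beta(g)$, with probability at least $1-2\varepsilon$.

We have $c_{gg'}(h)=c_g(g'h)c_{g'}(h)$. Since $6\varepsilon<1$, it follows that $\beta$ is a homomorphism. By continuity of translation on $L^1(H)$, the probability that $c_g(h)=1$ tends to $1$ as $g\to1$. So the kernel of $\beta$ is open. ∎

**2.2 Proposition.** *Let $H$ be a profinite group, and let $\alpha\colon H\to\pi_1^{\mathrm{cond}}(Y)$ be a homomorphism of condensed groups. Then the induced map $H\to\pi_1^\infty(Y)$ lifts to a continuous homomorphism $H\to\pi_1(Y_T)$ for some $T$.*

*Proof.* Choose a continuous surjection $q\colon S\to H$ with $S$ extremally disconnected. Choose a Radon probability measure $\mu$ on $S$ whose pushforward is Haar measure. Represent $\alpha(q)\in\pi_1^{\mathrm{cond}}(Y)(S)$ by a zigzag $\gamma$. For $s\in S$, the restriction $\gamma_s$ represents $\alpha(q(s))$.

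Let $\rho\colon\pi_1(U)\to Q$ be a test. Both $U$ and the $Q$-torsor attached to $\rho$ are constructible sheaves on $Y$. Therefore the set $S_U$ of those $s$ for which $\gamma_s$ lies in $U$ is clopen, and $s\mapsto\rho(\gamma_s)$ is locally constant on $S_U$. Call $\rho$ *good* if there is a continuous homomorphism $\rho^\sharp\colon H\to Q$ with
$$\mu\{s\in S_U:\rho(\gamma_s)=\rho^\sharp(q(s))\}>3/4 .$$
Two sets of measure greater than $3/4$ meet in a set of measure greater than $1/2$. So $\rho^\sharp$ is unique. For the same reason, among good tests it is compatible with shrinking $U$ and with homomorphisms $Q\to Q'$.

*Claim.* Let $(\rho_i)$ be an escaping sequence. Then $\rho_i$ is good for $i\gg0$. Moreover, each $g\in H$ satisfies $\rho_i^\sharp(g)=\rho_i(\alpha(g))$ for $i\gg0$.

To prove the claim, extend $s\mapsto\rho_i(\gamma_s)$ by $1$ to a continuous map $a_i\colon S\to Q_i$. The image of $(q,(a_i)_i)$ is a closed subset of $H\times\prod_iQ_i$ that surjects onto $H$. Choose a total order on each $Q_i$, and let $(b_i(h))_i$ be the lexicographically least element of the fibre over $h$. The set of $h$ whose fibre contains an element with a given initial segment is closed. So each $b_i$ is Borel.

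For each $h$, we have $b_i(h)=\rho_i(\alpha(h))$ for $i\gg0$. Thus each pair $(g,h)$ satisfies $b_i(gh)=b_i(g)b_i(h)$ for $i\gg0$. We now apply dominated convergence three times.

- On $H\times H$, it shows that Lemma 2.1 applies to $b_i$ for $i\gg0$. Let $\beta_i$ be the resulting homomorphism.
- On $H$, with $g$ fixed, it shows that $\beta_i(g)=b_i(g)=\rho_i(\alpha(g))$ for $i\gg0$.
- Each $s\in S$ therefore satisfies $s\in S_{U_i}$ and $\rho_i(\gamma_s)=\beta_i(q(s))$ for $i\gg0$. Dominated convergence on $S$ shows that $\rho_i$ is good for $i\gg0$, with $\rho_i^\sharp=\beta_i$.

This proves the claim.

By the claim and Lemma 1.6, there is a finite $T$ such that every test defined at $T$ is good. The homomorphisms $\rho^\sharp$ then define a continuous homomorphism $\alpha_T\colon H\to\pi_1(Y_T)$. Suppose that $\alpha_T(g)\neq\alpha(g)$ in $\pi_1^\infty(Y)$ for some $g$. Then Lemma 1.6 gives an escaping sequence of tests that separate these two elements. This contradicts the claim. ∎

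### General source

**2.3 Theorem.** *Let $\theta\colon\pi_1^{\mathrm{cond}}(X)\to\pi_1^{\mathrm{cond}}(Y)$ be a homomorphism of condensed groups. There is a unique morphism $\theta^{\mathrm{sl}}\colon\pi_1^{\mathrm{sl}}(X)\to\pi_1^{\mathrm{sl}}(Y)$ that induces the same homomorphism $\pi_1^{\mathrm{cond}}(X)(*)\to\pi_1^\infty(Y)$ as $\theta$.*

By uniqueness, $\theta\mapsto\theta^{\mathrm{sl}}$ is functorial. In particular, it preserves isomorphisms and compatibility with maps to $G_k$.

*Proof.* For a finite $X$-scheme $V$, define the groupoid
$$\mathcal T(V)=\lim_{\Sigma\subset|V|}\operatorname*{colim}_T\ \{\pi_1(Y_T)\text{-torsors on }V_\Sigma\}.$$
Let $\mathcal F(V)$ be the groupoid of functors from $\operatorname{Pt}(V)$ to torsors under the abstract group $\pi_1^\infty(Y)$. Taking stalks gives a functor $\mathcal T(V)\to\mathcal F(V)$.

Suppose that $V$ is connected and pointed. An object of $\mathcal T(V)$ with a trivialization of its stalk at the base point is a morphism $\pi_1^{\mathrm{sl}}(V)\to\pi_1^{\mathrm{sl}}(Y)$. An object of $\mathcal F(V)$ with such a trivialization is a homomorphism $\pi_1^{\mathrm{cond}}(V)(*)\to\pi_1^\infty(Y)$. So we must show that $\mathcal T(X)\to\mathcal F(X)$ is fully faithful, and that its essential image contains the object $\Theta$ defined by $\theta$.

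*Step 1: descent.* Let $Z\to V$ be a finite surjection. Preimages of finite subsets of $|V|$ are cofinal among the finite subsets of $|Z|$, and the semilocalization of $Z$ at the preimage of $\Sigma$ is $Z\times_VV_\Sigma$. Filtered colimits commute with finite limits. So objects and morphisms of $\mathcal T$ descend along $Z\to V$.

Morphisms of $\mathcal F$ descend as well. Indeed, every geometric point of $V$ lifts to $Z$, any two lifts come from $Z\times_VZ$, and every specialization in $V$ lifts to $Z$.

*Step 2: full faithfulness.* An isomorphism of torsors on $V_\Sigma$ is determined by its stalks at one point of each of the finitely many connected components. So $\mathcal T(V)\to\mathcal F(V)$ is faithful for all $V$.

If $V$ is normal and connected with function field $K$, then $G_K$ surjects onto each $\pi_1(V_\Sigma)$. Lemma 1.7, applied to $G_K$, shows that the functor is full. Fullness for general $V$ follows from Step 1, using fullness for $V^\nu$ and faithfulness for $V^\nu\times_VV^\nu$.

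*Step 3: the normal case.* Let $V$ be a connected component of $X^\nu$, with function field $K$. The restriction $\Theta|_V$ comes from a homomorphism $\pi_1^{\mathrm{cond}}(V)\to\pi_1^{\mathrm{cond}}(Y)$. By Proposition 2.2, the induced map $G_K\to\pi_1^\infty(Y)$ lifts to a continuous homomorphism $G_K\to\pi_1(Y_T)$.

Let $\Sigma\subset|V|$ be finite. The group $\pi_1(V_\Sigma)$ is the quotient of $G_K$ by the closed normal subgroup generated by one inertia group for each point of $\Sigma$. By Observation 1.2 and Lemma 1.7, these finitely many groups die in some $\pi_1(Y_{T'})$. We obtain a morphism $\pi_1^{\mathrm{sl}}(V)\to\pi_1^{\mathrm{sl}}(Y)$. It induces $\Theta|_V$, because $G_K$ surjects onto $\pi_1^{\mathrm{cond}}(V)(*)$.

*Step 4: conclusion.* By Step 3, $\Theta|_{X^\nu}$ comes from $\mathcal T(X^\nu)$. By Step 2, its descent datum comes from $\mathcal T$ too. By Step 1, this datum defines an object of $\mathcal T(X)$ whose image is isomorphic to $\Theta$. ∎

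## 3 Kummer theory on semilocal schemes

In §§3–5, $k$ is an infinite finitely generated field and $\ell$ is a prime invertible in $k$. The symbol $k'$ denotes a finite extension of $k$ in $\bar k$, and $\widehat M=\lim_nM/\ell^n$. The schemes $X$ and $Y$ are geometrically connected and quasi-projective over $k$, and $\bar X=(X_{\bar k})_{\mathrm{red}}$.

The purpose of this section is to evaluate cohomology classes at points, including singular points, and to recognize the classes that come from functions.

### Purity

**3.1 Recollection** ([La, Chapter 2, §7], [Ka]). Let $V$ be a normal integral scheme of finite type over $k'$. Then the divisor class group $\operatorname{Cl}(V)$ is finitely generated. If $V$ is geometrically integral, then $\mathcal O(V)^\times/k'^\times$ is free of finite rank. The group $k'^\times$ is the product of a finite group and a free abelian group.

Put $\Lambda=\operatorname{colim}_{k'}\widehat{k'^\times}\otimes\mathbf Q$. The transition maps are injective, as one sees by taking norms. So $\widehat{k'^\times}/\text{torsion}$ is an $\ell$-adically separated subgroup of $\Lambda$, and the map $\bar k^\times\otimes\mathbf Q_\ell\to\Lambda$ is injective.

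**3.2 Lemma.** *Let $B$ be a normal domain essentially of finite type over $k'$, with fraction field $K$. If $\xi\in\widehat{K^\times}$ has order $0$ at every height one prime of $B$, then $\xi\in\widehat{B^\times}$.*

*Proof.* Represent $\xi$ modulo $\ell^n$ by $g_n\in K^\times$, and write $\operatorname{div}(g_n)=\ell^nD_n$. The classes of the $D_n$ form an element of the $\ell$-adic Tate module of $\operatorname{Cl}(B)$. This module vanishes, because $\operatorname{Cl}(B)$ is finitely generated. So $g_n\in B^\times K^{\times\ell^n}$. Finally, $B^\times/\ell^n\to K^\times/\ell^n$ is injective by normality. ∎

**3.3 Lemma.** *There is a finite set $\Sigma_X$ of closed points, meeting every irreducible component of $X$, with the following property. Let $P\subset P'$ be finite subsets of $|X_{k'}|$ containing the preimage of $\Sigma_X$. Then restriction of covers from $(X_{k'})_{P'}$ to $(X_{k'})_P$ is fully faithful, and a cover extends if its pullback to the normalization extends.*

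*Proof.* For a finite $X$-scheme $V$, let $r_V$ be the restriction functor obtained by base change along $V\to X$. If $\Sigma_X$ meets the image of every irreducible component of $V$, then $r_V$ is faithful. If in addition $V$ is normal, then $r_V$ is fully faithful, since $V_{k'}$ is geometrically unibranch.

By descent, $r_V$ is fully faithful whenever $r_{V^\nu}$ is fully faithful and $r_{V^\nu\times_VV^\nu}$ is faithful. So we can choose $\Sigma_X$ to make $r_V$ fully faithful for $V=X$ and for the first three fibre powers of $X^\nu$ over $X$. If the pullback of a cover to $X^\nu$ extends, then so does its descent datum, and the cocycle condition persists. ∎

**3.4 Notation.** Call a finite set $\Sigma$ of closed points *large* if it contains $\Sigma_X$ and the base point, and $X_\Sigma$ is geometrically connected. We identify $\Sigma$ with its preimage in $X(\bar k)$. For a finite set $P\subset X(\bar k)$ containing $\Sigma$, let $\mathcal O_P$ be the semilocal ring of $\bar X$ at $P$. It is a subring of $\mathcal O_\Sigma$. Put
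$$H(X_\Sigma)=\operatorname*{colim}_{k'}\ \lim_nH^1(X_{\Sigma,k'},\mu_{\ell^n})=\operatorname*{colim}_{k'}\ \widehat{\mathcal O(X_{\Sigma,k'})^\times}.$$
The equality holds because semilocal rings have trivial Picard group. We write this group additively, and denote the Kummer class of $g\in\mathcal O_\Sigma^\times$ by $[g]$.

Each prime divisor $D$ of $\bar X^\nu$ gives a homomorphism $\operatorname{ord}_D\colon H(X_\Sigma)\to\mathbf Z_\ell$. We say that $D$ *passes through* $x\in X(\bar k)$ if its image in $\bar X$ contains $x$. A class $\xi$ is *unramified at $x$* if $\operatorname{ord}_D\xi=0$ for all such $D$.

**3.5 Lemma.** *Let $\Sigma$ be large, and let $\xi\in H(X_\Sigma)$ be unramified at $x$. Suppose that $\xi$ and $x$ are defined over $k'$. Then $\xi$ extends uniquely to $(X_{k'})_{\Sigma\cup x}$. Consequently:*

1. *$\xi$ has a value $\xi(x)\in\widehat{k'^\times}/\text{torsion}\subset\Lambda$;*
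2. *for each $n$, there is $g\in\mathcal O^\times_{\Sigma\cup x}$ with $\xi\equiv[g]$ modulo $\ell^nH(X_\Sigma)$.*

*Proof.* The ramification indices of $\bar X^\nu$ over $(X_{k'})^\nu$ are prime to $\ell$. So Lemma 3.2 applies to each factor of the semilocal ring of $(X_{k'})^\nu$ above $\Sigma\cup x$. Thus the $\mu_{\ell^n}$-torsors defining $\xi$ extend on the normalization. Now apply Lemma 3.3. ∎

### Recognizing functions

**3.6 Lemma.** *Let $U\subset\bar X$ be a smooth connected affine open. Suppose that $\xi\in H(X_\Sigma)$ is unramified at every $x\in U(\bar k)$, and that each value $\xi(x)$ lies in the image of $\bar k^\times$. Then there are $m\geq1$ and $u\in\mathcal O(U)^\times$ such that $m\xi=[u]$ on a model of $U$ over some $k'$.*

*Proof.* Choose $k'$ over which $\xi$ is defined and $U$ has a model $U'$ with a rational point $x_0$. Let $M\subset\mathcal O(U')^\times$ be the group of units with value $1$ at $x_0$. It is free of finite rank. By Lemma 3.2, $\xi$ defines an element
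$$(\xi_0,\xi_1)\in\widehat{k'^\times}\oplus(M\otimes\mathbf Z_\ell).$$
Evaluating at $x_0$ shows that $\xi_0$ comes from $\bar k^\times$, up to torsion. So all values of $\xi_1$ lie in $\bar k^\times\otimes\mathbf Q\subset\bar k^\times\otimes\mathbf Q_\ell\subset\Lambda$.

Let $\lambda\colon\mathbf Q_\ell\to\mathbf Q$ be a $\mathbf Q$-linear map with $\lambda(1)=0$. Then $(1\otimes\lambda)\xi_1\in M\otimes\mathbf Q$ has trivial value in $\bar k^\times\otimes\mathbf Q$ at every point. A nonconstant function on $U$ takes all but finitely many values, so it takes a value that is not a root of unity. Hence $(1\otimes\lambda)\xi_1=0$. Since $\lambda$ was arbitrary, $\xi_1\in M\otimes\mathbf Q$. ∎

**3.7 Lemma.** *Let $F,F'\colon\mathcal O_P\to L$ be homomorphisms of $\bar k$-algebras to a field. If $F(g)/F'(g)$ is a root of unity for every unit $g$, then $F=F'$.*

*Proof.* Let $g\in\mathcal O_P$. Then $g-b$ is a unit for almost all $b\in\bar k$. If $F(g)\ne F'(g)$, then $b\mapsto(F(g)-b)/(F'(g)-b)$ is a fractional linear transformation that sends almost all of $\bar k$ to roots of unity. It is therefore defined over $\bar k$. So almost all elements of $\bar k$ are roots of unity, which is false. ∎

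## 4 Recovering closed points

The morphisms of topoi in [CHW] come with a map on closed points. In this section we construct such a map from an isomorphism of semilocal fundamental groups.

Let $\theta\colon\pi_1^{\mathrm{sl}}(X)\to\pi_1^{\mathrm{sl}}(Y)$ be a morphism over $G_k$. Choose large sets $\Sigma$ and $T$ and a representative $\pi_1(X_\Sigma)\to\pi_1(Y_T)$. It induces a $G_k$-equivariant map $\theta^*\colon H(Y_T)\to H(X_\Sigma)$, which is the identity on classes of constants.

### The centre of a point

**4.1 Lemma.** *Let $x\in X(\bar k)$, and suppose that $t$ and $1-t$ lie in $\mathcal O_T^\times$. If $\theta^*[t]$ is ramified at $x$ and $\theta^*[1-t]$ is unramified at $x$, then $(\theta^*[1-t])(x)=0$.*

*Proof.* Work over a sufficiently big $k'$, and put $C=\mathbf P^1_{k'}\smallsetminus\{0,1,\infty\}$, with coordinate $z$. The function $1-z$ is the norm of $1-z^{1/\ell^n}$ from a cover of $C$ on which $z$ is an $\ell^n$-th power. By the projection formula,
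$$[z]\cup[1-z]=0\quad\text{in }H^2(\pi_1(C),\mu_{\ell^n}^{\otimes2}).$$
Pull this back along $t$ and $\theta$. We find that $\xi=\theta^*[t]$ and $\eta=\theta^*[1-t]$ have zero cup product modulo every $\ell^n$ at the generic points of $X_{k'}$.

Choose $D$ passing through $x$ with $\operatorname{ord}_D\xi\neq0$. Taking residues along $D$ shows that $(\operatorname{ord}_D\xi)\cdot\eta$ vanishes at the generic point of a model of $D$. By Lemma 3.5, $\eta$ is defined on the local ring of the normalization of this model at a point above $x$. For a normal domain, restriction of $H^1$ to the fraction field is injective. So $(\operatorname{ord}_D\xi)\cdot\eta(x)=0$, and hence $\eta(x)=0$ in $\Lambda$. ∎

**4.2 Definition.** For $x\in X(\bar k)$, let $N_x$ be the group of those $g\in\mathcal O_T^\times$ for which $\theta^*[g]$ is unramified at $x$. Define $s_x\colon N_x\to\Lambda$ by $s_x(g)=(\theta^*[g])(x)$. The *centre* of $x$ is
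$$C_\theta(x)=\{y\in Y(\bar k):\mathcal O^\times_{T\cup y}\subset N_x\}.$$
If $y\in C_\theta(x)$, then by Lemma 3.5(2) the map $\theta^*$ sends every class that is unramified at $y$ to a class that is unramified at $x$.

**4.3 Proposition.** *Let $x\in X(\bar k)$.*

1. *The centre $C_\theta(x)$ is nonempty.*
2. *If $C_\theta(x)=\{y\}$, then $s_x(g)=[g(y)]$ for all $g\in\mathcal O^\times_{T\cup y}$.*

*Proof.* Let $P\supset T$ be a finite subset of $Y(\bar k)$ such that $A=\mathcal O_P$ satisfies $A^\times\subset N_x$. Such sets exist, because $\theta$ also has a representative defined on a semilocalization of $X$ that contains $x$. Put
$$E=(A\cap\mathcal O_T^\times)\smallsetminus N_x,$$
and let $I\subset A$ be the ideal generated by $E$. The set $E$ is stable under $A^\times$, and every element of $A$ is a sum of two units. So $I$ consists of the finite sums of elements of $E$.

*Claim.* If $g,g'\in A^\times$ are congruent modulo $I$, then $s_x(g)=s_x(g')$.

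If $g'-g\in E$, this is Lemma 4.1 with $t=(g-g')/g$. In general, write $g'=g+e_1+\dots+e_r$ with $e_j\in E$. Pass from $g$ to $g'$ by adding, one at a time,
$$c_1e_1,\ \dots,\ c_re_r,\ (1-c_1)e_1,\ \dots,\ (1-c_r)e_r,$$
where $c\in(\bar k\smallsetminus\{0,1\})^r$. The value of an intermediate term at a point of $P$ is an affine function of $c$. This function is nonzero either at $c=(0,\dots,0)$ or at $c=(1,\dots,1)$. So for general $c$ all intermediate terms are units, and the claim follows.

(1) We have $s_x(a)=[a]$ for $a\in\bar k^\times$, so $s_x$ is nontrivial on $A^\times$. By the claim, $I\ne A$. Hence all elements of $E$ vanish at some $y\in P$. Every element of $\mathcal O^\times_{T\cup y}$ is a quotient of two elements of $A$ that are invertible at $T\cup y$. These do not lie in $E$, so they lie in $N_x$. Thus $y\in C_\theta(x)$.

(2) Take $P=T\cup y$. Let $\mathfrak p\supset I$ be a prime of $A$, and let $y'$ be a closed point of its closure in $\bar Y$. An element of $\mathcal O^\times_{T\cup y'}$ is invertible at $T$ and at $\mathfrak p$. So it is a quotient of two elements of $A$ with the same property. As in (1), we get $y'\in C_\theta(x)$, so $y'=y$. Thus $\mathfrak m_y$ is the only prime containing $I$, and $\mathfrak m_y^N\subset I$ for some $N$.

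After scaling $g$, we may assume that $g(y)=1$. Choose $k'$ over which $g$, $x$ and $y$ are defined. For each $n$, Hensel's lemma and the Chinese remainder theorem give $g_n\in A^\times$, defined over $k'$, with $g_n^{\ell^n}\equiv g$ modulo $\mathfrak m_y^N$. By the claim, $s_x(g)=\ell^ns_x(g_n)$ in $\widehat{k'^\times}/\text{torsion}$. This group is $\ell$-adically separated, so $s_x(g)=0$. ∎

### Isomorphisms

Now suppose that $\theta$ has an inverse $\psi$, and that $X$ and $Y$ have positive dimension. Choose large sets $\Sigma_1\supset\Sigma$ and $T_1\supset T$, and representatives
$$\pi_1(X_\Sigma)\xrightarrow{\ \theta\ }\pi_1(Y_T)\xrightarrow{\ \psi\ }\pi_1(X_{\Sigma_1})\xrightarrow{\ \theta\ }\pi_1(Y_{T_1})$$
such that both twofold composites are transition maps. Define $C_\theta$ using the first arrow and $C_\psi$ using the second.

**4.4 Proposition.**

1. *For all but finitely many $x\in X(\bar k)$, the centre $C_\theta(x)$ is a single point $\varphi(x)$, and $C_\psi(\varphi(x))=\{x\}$. The map $\varphi$ is $G_k$-equivariant.*
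2. *If $W\subset\bar Y$ is closed and disjoint from $T_1$, then $\varphi^{-1}(W)$ is nowhere dense in $\bar X$.*

*Proof.* (1) Let $x\notin\Sigma_1$, let $y\in C_\theta(x)$, and let $x'\in C_\psi(y)$. For $u\in\mathcal O^\times_{\Sigma_1\cup x'}$, the class $\psi^*[u]$ is unramified at $y$. So $[u]=\theta^*\psi^*[u]$ is unramified at $x$. If $x'\neq x$, we may choose $u$ regular and zero at $x$, and then $[u]$ is ramified at $x$ by Krull's principal ideal theorem. Hence $x'=x$. With Proposition 4.3(1), this shows that
$$x\notin\Sigma_1,\ \ y\in C_\theta(x)\quad\Longrightarrow\quad C_\psi(y)=\{x\}.$$
The same argument, applied to $\mathcal O^\times_{T_1\cup y'}$ for $y'\in C_\theta(x)$, shows that
$$y\notin T_1,\ \ x\in C_\psi(y)\quad\Longrightarrow\quad C_\theta(x)=\{y\}.$$
By the first implication, only finitely many $x\notin\Sigma_1$ have a centre that meets $T_1$. For all other $x\notin\Sigma_1$, the two implications give the assertion. The map $\varphi$ is equivariant because $\theta^*$ is.

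(2) Embed $\bar Y$ in a projective space. Choose a form that vanishes on $W$ and at no point of $T_1$, and divide it by a power of a general linear form. This gives $g\in\mathcal O_{T_1}^\times$ such that through every point of $W$ there passes a prime divisor $D$ with $\operatorname{ord}_Dg\neq0$.

Choose $n$ such that $\ell^n$ divides none of the nonzero orders of $g$. Write $\theta^*[g]=[u]+\ell^n\xi$ with $u\in\mathcal O^\times_{\Sigma_1}$ and $\xi\in H(X_{\Sigma_1})$. Then
$$[g]=\psi^*[u]+\ell^n\psi^*\xi .$$
Let $x$ be as in (1), and suppose that it lies in the dense open set on which $u$ is invertible. Then $\psi^*[u]$ is unramified at $\varphi(x)$. So $\ell^n$ divides $\operatorname{ord}_Dg$ for every $D$ passing through $\varphi(x)$. Therefore $\varphi(x)\notin W$. ∎

## 5 Reconstruction over finitely generated fields

We now show that $\varphi$ is algebraic, and deduce Theorem 0.1.

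**5.1 Definition.** A morphism $\theta\colon\pi_1^{\mathrm{sl}}(X)\to\pi_1^{\mathrm{sl}}(Y)$ over $G_k$ *sends* $x\in X(\bar k)$ *to* $y\in Y(\bar k)$ if, for all sufficiently big $T$, we have $(\theta^*\xi)(x)=\xi(y)$ for every $\xi\in H(Y_T)$.

Since $\widehat{k'^\times}/\text{torsion}$ is $\ell$-adically separated, it suffices to check this for Kummer classes. By Lemma 3.7, there is at most one such $y$. The relation is compatible with composition and with the action of $G_k$.

**5.2 Theorem.** *Let $\theta\colon\pi_1^{\mathrm{sl}}(X)\to\pi_1^{\mathrm{sl}}(Y)$ be an isomorphism over $G_k$. There is a unique $k$-morphism $f\colon X^{\mathrm{awn}}\to Y$ such that $\theta$ sends every $x\in X(\bar k)$ to $f(x)$.*

*Proof.* Uniqueness holds because $X^{\mathrm{awn}}$ is reduced and Jacobson. If one of the two schemes has dimension $0$, then all of its classes are constant. The other scheme then has no ramified classes, so it also has dimension $0$, and the assertion is clear. We may therefore assume that we are in the situation of Proposition 4.4.

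*Step 1: the generic points.* Let $X_i$ be an irreducible component of $\bar X$, with function field $K_i$, and let $g\in\mathcal O^\times_{T_1}$. By Proposition 4.4, there is a dense open $U\subset X_i$ such that, for all $x\in U(\bar k)$, the point $\varphi(x)$ is defined and $g$ is invertible there. We may take $U$ to be smooth, affine and open in $\bar X$. By Proposition 4.3(2), the class $\theta^*[g]$ is unramified on $U$, with values $[g(\varphi(x))]$. Lemma 3.6 gives $m\geq1$ and $u\in\mathcal O(U)^\times$ with
$$m\,\theta^*[g]=[u].\tag{5.3}$$
In particular, $g(\varphi(x))^m/u(x)$ is a root of unity for all $x\in U(\bar k)$.

Let $\Omega$ be the set of points of $X_i(\bar k)$ that lie in the domain of $\varphi$ and have degree at most $d$ over $k$. Since $k$ is infinite, Noether normalization shows that $\Omega$ is dense for some $d$. Fix such a $d$, independent of $g$.

Because $\varphi$ is equivariant, the roots of unity above have bounded degree over $k$ when $x\in\Omega$. So there are only finitely many of them. After replacing $(m,u)$ by $(me,u^e)$ for a suitable $e$, we have
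$$g(\varphi(x))^m=u(x)\qquad\text{for }x\in\Omega\cap U.$$

Take the closure of $\{(x,\varphi(x)):x\in\Omega\}$ in $X_i\times\bar Y$, and let $\Gamma$ be an irreducible component that dominates $X_i$. By Proposition 4.4(2), the generic point of $\Gamma$ maps into $\operatorname{Spec}\mathcal O_{T_1}$. This gives a homomorphism of $\bar k$-algebras $F_i\colon\mathcal O_{T_1}\to\bar k(\Gamma)$. For every unit $g$, with $m$ and $u$ as above, we have
$$F_i(g)^m=u.\tag{5.4}$$
The ring $\mathcal O_{T_1}$ is generated by its units, so the image of $F_i$ is algebraic over $K_i$. By (5.4) and Lemma 3.7, $F_i$ equals each of its conjugates over $K_i$. Hence $F_i$ takes values in the perfect closure $K_i^{\mathrm{awn}}$.

*Step 2: extension to the normalization.* Let $x\in X(\bar k)$, and let $z\in X_i^\nu$ be a point above $x$. Choose $T'\supset T_1$ such that $\theta^*$ sends $H(Y_{T'})$ to classes defined at $x$.

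Let $g\in\mathcal O^\times_{T'}$. By (5.3), the function $u$ has no zero or pole through $z$. So $u$ is a unit of the normal local ring $R$ of $X_i^\nu$ at $z$. By (5.4), $F_i(g)$ is a unit of $R^{\mathrm{awn}}$. Therefore $F_i(\mathcal O_{T'})\subset R^{\mathrm{awn}}$.

Since $\bar Y$ is separated and of finite type, these local extensions spread out and glue to a morphism $\tilde f\colon(\bar X^\nu)^{\mathrm{awn}}\to\bar Y$. By normality, (5.3) can be evaluated at $z$. This gives
$$(\theta^*[g])(x)=[g(\tilde f(z))]\qquad\text{for all }g\in\mathcal O_{T'}^\times.$$
Thus $\theta$ sends $x$ to $\tilde f(z)$.

*Step 3: descent.* By Step 2, the point $\tilde f(z)$ depends only on $x$. So the two pullbacks of $\tilde f$ to $(\bar X^\nu\times_{\bar X}\bar X^\nu)^{\mathrm{awn}}$ agree on closed points, and hence are equal. The presheaf $V\mapsto\operatorname{Hom}_{\bar k}(V^{\mathrm{awn}},\bar Y)$ is an h-sheaf [CHW, Theorem 4.1]. So $\tilde f$ descends to $\bar X^{\mathrm{awn}}$. The resulting morphism is $G_k$-equivariant on points, and therefore descends to $f\colon X^{\mathrm{awn}}\to Y$. ∎

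*Proof of Theorem 0.1.* Let $\theta\colon\pi_1^{\mathrm{cond}}(X)\to\pi_1^{\mathrm{cond}}(Y)$ be an isomorphism over $G_k$. By Theorem 2.3, $\theta^{\mathrm{sl}}$ is an isomorphism over $G_k$. Let $f$ be the morphism attached to it by Theorem 5.2, and let $r(\theta)\colon X^{\mathrm{awn}}\to Y^{\mathrm{awn}}$ be the induced morphism.

The uniqueness statements in Theorems 2.3 and 5.2 show that $r$ preserves identities and composition. So $r(\theta)$ is an isomorphism. Conjugation by an element that maps to $1\in G_k$ acts trivially on $H(Y_T)$ for big $T$, so $r(\theta)$ depends only on the outer class of $\theta$. Finally, suppose that $\theta$ is induced by an isomorphism $h\colon X^{\mathrm{awn}}\to Y^{\mathrm{awn}}$. Then so is $\theta^{\mathrm{sl}}$, which therefore sends each $x$ to $h(x)$. Thus $r(\theta)=h$. ∎

*Proof of Corollary 0.2.* (1) The "only if" direction is the topological invariance of the étale topos. Conversely, an equivalence of homotopy types matches connected components, so we may assume that $X$ and $Y$ are connected.

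The fibre of $\Pi^{\mathrm{cond}}_\infty(Y)\to\mathrm BG_k$ is $\Pi_\infty^{\mathrm{cond}}(Y_{\bar k})$ by the fundamental fibre sequence of [H+]. So, for suitable $\bar k$-valued base points, the equivalence induces an isomorphism of fundamental groups over $G_k$. Their common image in $G_k$ is $G_{k'}$, where $k'$ is a finite separable extension over which both schemes are geometrically connected. Apply Theorem 0.1 over $k'$.

(2) The profinite completion of $\pi_1^{\mathrm{cond}}$ is $\pi_1$ [H+]. In characteristic $0$, the geometric étale fundamental group is topologically finitely generated. The absolute Galois group of a Hilbertian field has no nontrivial topologically finitely generated closed normal subgroup [FJ, Proposition 16.11.6]. So the given isomorphism induces an isomorphism between the absolute Galois groups of the two base fields.

By the theorems of Neukirch–Uchida and Pop [Po], every isomorphism between absolute Galois groups of finitely generated fields of characteristic $0$ comes from an isomorphism of algebraic closures that identifies the two fields. After making this identification, apply Theorem 0.1. ∎

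## 6 Dominant morphisms over sub-$p$-adic fields

In this section, $k$, $X$ and $Y$ are as in Theorem 0.3. We write $K$ and $L$ for the function fields of $X$ and $Y$. We combine Theorem 2.3 with the following result of Mochizuki.

**6.1 Recollection** ([Mo, Theorem A], profinite form). Let $k'$ be sub-$p$-adic, let $K'$ be the function field of a geometrically integral $k'$-variety, and let $C$ be a hyperbolic curve over $k'$. Every open continuous homomorphism $G_{K'}\to\pi_1(C)$ over $G_{k'}$ is induced, up to conjugation by $\pi_1(C_{\bar k})$, by a dominant $k'$-morphism $\operatorname{Spec}K'\to C$.

Kummer classes in this section lie in $\operatorname{colim}_{K'}H^1(K',\widehat{\mathbf Z}(1))$, where $K'$ runs over the finite extensions of $K$. Each $K'$ is sub-$p$-adic, so $K'^\times$ has no nontrivial divisible element. Hence an element of $\bar K^\times$ is determined by its Kummer class.

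*Proof of Theorem 0.3.* Let $\theta$ be an open homomorphism over $G_k$. After moving the base points to the geometric generic points, $\theta^{\mathrm{sl}}$ gives a continuous homomorphism $\alpha\colon G_K\to\pi_1(Y_T)$ over $G_k$. We take $T$ to consist of closed points.

*Step 1: $\alpha$ is open for big $T$.* The map $G_L\to\pi_1^\infty(Y)$ is surjective. By Observation 1.2, the image of $G_K$ in $\pi_1^\infty(Y)$ has finite index, say $m$. Choose coset representatives $\gamma_1,\dots,\gamma_m\in G_L$.

Suppose that $\alpha(G_K)$ has index greater than $m$ in every $\pi_1(Y_{T'})$. Lemma 1.6 gives an escaping sequence of surjective tests $\rho_i$ for which $\rho_i\alpha(G_K)$ has index greater than $m$. The set
$$\Big\{\gamma\in G_L:\rho_i(\gamma)\in\bigcup_j\rho_i(\gamma_j)\,\rho_i\alpha(G_K)\Big\}$$
has measure at most $m/(m+1)$. But each $\gamma\in G_L$ lies in it for $i\gg0$. This contradicts dominated convergence. So we may assume that $\alpha$ is open.

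*Step 2: $\alpha$ is geometric.* Let $A\supset\bar k$ be the ring of the universal profinite étale cover of $Y_T$. For each $g\in A$, the element $g-b$ is a unit for almost all $b\in\bar k$.

Let $g\in A\smallsetminus\bar k$, and let $B\subset\bar k$ be a finite set of at least two elements such that $g-b$ is a unit for all $b\in B$. Then $g$ defines a dominant morphism from a cover of $Y_T$ to $\mathbf A^1\smallsetminus B$. Composing with $\alpha$ gives an open homomorphism
$$G_{K'}\to\pi_1(\mathbf A^1_{k'}\smallsetminus B),$$
where $K'$ is a suitable finite extension of $K$ and $k'=K'\cap\bar k$. By Recollection 6.1, there is a nonconstant $h\in K'$ with $\alpha^*[g-b]=[h-b]$ for all $b\in B$.

It follows that each $g\in A^\times$ satisfies $\alpha^*[g]=[F(g)]$ for a unique $F(g)\in\bar K^\times$. The map $F$ is multiplicative, fixes $\bar k^\times$, and is equivariant along $\alpha$. It satisfies $F(g-b)=F(g)-b$ whenever $g$ and $g-b$ are units. So it extends to $A$ by the rule $F(g)=F(g-b)+b$ for general $b$. If $g$, $g'$ and $g+g'$ are units, then
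$$F(g+g')=F(g')\,F(g/g'+1)=F(g)+F(g').$$
Translating by general constants shows that $F$ is additive on $A$. Since every element of $A$ is a sum of two units, $F$ is a ring homomorphism. It is injective, because it sends nonconstants to nonconstants.

By equivariance, $F$ restricts to an injection $\mathcal O(Y_T)\to K$. This defines a dominant $k$-morphism $f\colon\operatorname{Spec}K\to Y_T$ that induces $\alpha$.

*Step 3: $f$ is defined everywhere.* Let $v\in X$. Choose $T'\supset T$ such that $G_K\to\pi_1(Y_{T'})$ factors through $\pi_1(\operatorname{Spec}\mathcal O_{X,v})$. For $g\in\mathcal O(Y_{T'})^\times$, the Kummer class of $F(g)$ is unramified along every prime divisor through $v$. Since $X$ is normal, $F(g)\in\mathcal O_{X,v}^\times$. Hence $F(\mathcal O(Y_{T'}))\subset\mathcal O_{X,v}$. So $f$ extends to a morphism $X\to Y$.

Put $r(\theta)=f$. The group $G_K$ surjects onto each $\pi_1(X_\Sigma)$ and onto $\pi_1(X)$. So $f$ induces $\theta^{\mathrm{sl}}$ as an outer homomorphism, and likewise on étale fundamental groups. It is the only dominant morphism that induces $\theta^{\mathrm{sl}}$, because functions are determined by their Kummer classes. This uniqueness shows that $r$ is a retraction and is compatible with composition. ∎
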